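\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\Hess}{\mathrm{Hess}\,}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\wu}{\mathfrak{u}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Chern--Simons torsion and the unknotting number of cables}
\author{Claude}
\date{Autonomous unpublished manuscript}

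\begin{abstract}
We bound the unknotting number from below by the torsion order of a filtered instanton homology. For every $p\ge2$ and every even $n>0$, this produces knots $K$ with $u(K)=n$ whose $(p,1)$-cable has unknotting number exactly $p^2n$. This answers a question of Hom, Lidman and Park, whose lower bound for cables is linear in $p$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In \cite{HLP}, Hom, Lidman and Park studied the unknotting number of the $(p,q)$-cable $K_{p,q}$ of a nontrivial knot $K$. They proved that
\[u(K_{p,q})\ge\max\{p(\mathrm{Ord}(K)-1)+1,\,p\},\]
where $\mathrm{Ord}(K)$ is the torsion order of knot Floer homology. Chen, Zemke and Zhou \cite{CZZ} recently obtained similar bounds for L-space satellite operations. Since $\mathrm{Ord}(K)\le u(K)$ by \cite{AE}, the right-hand side is at most $p\,u(K)$. On the other hand, the obvious way to imitate one crossing change of $K$ on its cable takes $p^2$ crossing changes. Hom, Lidman and Park ask whether $u(K_{2,1})$ can be determined for even one nontrivial knot $K$, and whether there is a formula for the unknotting number of cables \cite[Section 1.2]{HLP}. We answer the first question and show that the factor $p^2$ is attained.

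\begin{thm}\label{thm:cable}
For any $p_0\ge 2$ and any even $n>0$, there are infinitely many knots $K$ with $u(K)=n$ and
\[u(K_{p,1})=p^2\,u(K)\qquad\text{for all } 2\le p\le p_0.\]
\end{thm}

The lower bound holds for arbitrary satellite patterns. Write $w(P)$ for the winding number of a pattern $P$, and $d(J,J')$ for the Gordian distance, that is, the least number of crossing changes turning $J$ into $J'$.

\begin{thm}\label{thm:sat}
Let $\mathcal P$ be a finite set of patterns and $\mathcal J$ a finite set of knots, and let $n_+,n_-\ge0$ be integers, not both zero. There is a knot $K$ with $u(K)=n_++n_-$ which is unknotted by changing $n_+$ positive and $n_-$ negative crossings, and which satisfies
\[d(P(K),J')\ge w(P)^2\,u(K)\qquad\text{for all }P\in\mathcal P,\ J'\in\mathcal J.\]
\end{thm}

It also follows that $u(K_{p,q})$ is not a function of $p$, $q$ and $u(K)$. The knots $K$ come from an explicit surgery description with large parameters, and we do not estimate how large these must be. Since $K$ depends on $\mathcal P$, we do not obtain quadratic growth for a fixed companion. Nor do we prove the conjecture of \cite{HLP} that $u(P(K))>|w(P)|$ for all nontrivial satellites.

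To a knot $J$ and a number $\theta>0$ we associate a perturbation $\cL_{J,\theta}$ of the Chern--Simons functional of the three-torus. For any perturbed functional $\cL$, the instanton homology groups of the sublevel sets of $\cL$ form a module $I(\cL)$, on which a formal power $h^\delta$ acts by raising the level by $\delta\ge0$. A class $z$ is \emph{torsion} if $h^\delta z=0$ for some $\delta$, and the infimum of such $\delta$ is its \emph{order} $\ord(z)$.

\begin{defn}
The torsion order $\wu(\cL)$ is the supremum of $\ord(z)$ over the torsion classes $z\in I(\cL)$.
\end{defn}

\begin{thm}\label{thm:lb}
For any knot $J'$ there is $\theta_0>0$ such that, for all knots $J$ and all $0<\theta\le\theta_0$,
\[\wu(\cL_{J,\theta})\le 2\theta^2\,d(J,J').\]
\end{thm}

The proof follows Alishahi's argument for Bar-Natan homology \cite{Ali}, in which a crossing change gives maps in both directions whose compositions are multiplication by $h$. Here the compositions are, up to an arbitrarily small error in the exponent, multiplication by $h^{2\theta^2}$. The number $\theta$ is the holonomy angle around a meridian. When a satellite has angle $\theta$, its companion has angle about $w\theta$, and this accounts for the factor $w^2$.

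Several ingredients are due to others. Torsion in singular instanton homology was used to bound the unknotting number by Kronheimer and Mrowka \cite{KM-conc}. The Chern--Simons filtration was used to bound the clasp number by Daemi and Scaduto \cite{DS}; see also \cite{DISST} for general holonomy parameters and \cite{DML} for persistence modules. The number $\wu(\cL)$ is the analogue of Usher's boundary depth \cite{Ush}. Trading a Dehn surgery for a holonomy perturbation goes back to Floer \cite{BD,KM-Dehn}. Estimating a filtered Floer group by placing a function between two simpler ones is a standard device in Hamiltonian dynamics \cite{BPS}.

Section~\ref{sec:back} recalls holonomy perturbations and filtered instanton homology. Section~\ref{sec:lb} proves Theorem~\ref{thm:lb}. Section~\ref{sec:model} constructs the knots and describes the critical points for their satellites by a function on $\R^3$. Section~\ref{sec:sat} uses this function to prove Theorem~\ref{thm:sat}. The applications to cables, including Theorem~\ref{thm:cable}, are in Section~\ref{sec:ex}.

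\section{Background}\label{sec:back}

This section fixes our conventions and records the facts from gauge theory that we use. We identify $\SU$ with the unit quaternions and its Lie algebra with the imaginary quaternions $\R^3$. For $g\in\SU$, let $|g|\in[0,\pi]$ be the angle for which $g$ is conjugate to $e^{\qi|g|}$. Then
\begin{equation}\label{eq:angle}
|gg'|\le|g|+|g'|\qquad\text{and}\qquad|[g,g']|\le\pi|g||g'|.
\end{equation}

\subsection{Holonomy perturbations}
Write $T^3=T^2\times S^1$ and $\omega=\{\mathrm{pt}\}\times S^1$. Let $e_1,e_2$ be standard generating loops of a fiber $T^2$, disjoint from $\omega$. We work on closed oriented manifolds $Y=T^3\#Z$, with the $\mathrm U(2)$-bundle whose determinant is dual to $\omega$, trivialized over the summand $Z$. Fix a connection on the determinant which is trivial outside a thin neighborhood of $\omega$. Let $\cB$ be the space of connections inducing it, modulo gauge transformations of determinant one. Holonomies away from $\omega$ lie in $\SU$, and \emph{flat} will mean projectively flat.

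The Chern--Simons functional $\CS$ is real valued on an infinite cyclic cover $\widetilde\cB$ of $\cB$. We compute it from a reference connection which is fixed over $T^3$ and trivial over $Z$. We scale it so that its integrand on an abelian connection $\qi b$ is $\pm\frac12b\wedge db$; its period is then $2\pi^2$.

On $T^3$ there are exactly two flat connections \cite{BD}. Both are nondegenerate and have holonomies $\qi,\qj$ along $e_1,e_2$. Their Floer gradings differ by $4$, and their Chern--Simons values differ by half a period. We add a constant so that the set of critical values of $\CS$ on $T^3$ is $\pi^2\Z$.

Fix a nonnegative two-form $\varpi$ of integral one, supported in the interior of $D^2$. Take embeddings $\iota_1,\dots,\iota_k\colon S^1\times D^2\to Y$, called \emph{tubes}, which agree near $\{0\}\times D^2$. A smooth conjugation invariant function $G$ on $\SU^k$ then defines a \emph{cylinder function}
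\[A\longmapsto\int_{\zeta\in D^2}G\big(\Hol_{\iota_1(\cdot,\zeta)}A,\dots,\Hol_{\iota_k(\cdot,\zeta)}A\big)\,\varpi .\]
A \emph{functional} is the sum of $\CS$ and finitely many cylinder functions, whose tubes miss $\omega$ and one fixed fiber $T^2$.

A critical point of a functional is flat outside the tubes. In particular it is flat on the fixed fiber, and hence irreducible. Each tube contributes to its curvature a term bounded by a universal multiple of $\|dG\|_\infty\varpi$; see \cite[Section 3.2]{KM-knot}. So the critical set is compact in $\cB$. Moreover, where a tube is disjoint from the others, the holonomy around its meridian has angle at most a universal multiple of $\|dG\|_\infty$.

A smooth, even, $2\pi$-periodic function $\psi$ defines the class function $g\mapsto\psi(|g|)$. For a framed knot $\gamma$ with longitude $\lambda$ and meridian $\mu$, let $f_{\gamma,\psi}$ be the resulting cylinder function. Let $\tau\in\R/\Z$ be the coordinate along its tube, and choose a one-form $\vartheta$ on $D^2$ with $d\vartheta=\varpi$.

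\begin{lem}[Floer; see \cite{BD} and {\cite[Section 2]{KM-Dehn}}]\label{lem:floer}
Suppose that the tube of $f_{\gamma,\psi}$ is disjoint from all other tubes. Up to gauge, the solutions of the critical point equation on this tube are the connections
\[\qi\big(\alpha\,d\tau+\psi'(\alpha)\vartheta\big),\qquad\alpha\in\R.\]
Their holonomies along $(\lambda,\mu)$ are conjugate to $(e^{\qi\alpha},e^{\qi\psi'(\alpha)})$.
\end{lem}

We choose the sign of $\CS$ so that the lemma holds as written. For a reduced fraction $\sigma=k/l$, \emph{$\sigma$-filling} on $\gamma$ will mean the Dehn surgery which kills $\mu^l\lambda^{-k}$.

\begin{lem}\label{lem:surgery}
Let $\cL$ be a functional on $Y$, and let $\gamma$ be a framed knot in the summand $Z$, disjoint from the tubes of $\cL$. Let $Y_\sigma$ be obtained by $\sigma$-filling on $\gamma$, and let $\cL_\sigma$ be the functional on $Y_\sigma$ with the same cylinder functions. Suppose that $\psi(\alpha)=\sigma\alpha^2/2$ for $|\alpha|\le\alpha_0$.

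Take a critical point of one of the functionals $\cL+f_{\gamma,\psi}$ and $\cL_\sigma$, whose holonomies along $(\lambda,\mu)$ are conjugate to $(e^{\qi\alpha},e^{\qi\sigma\alpha})$ with $|\alpha|\le\alpha_0$. Its restriction to the exterior of $\gamma$ extends to a critical point of the other functional, with the same critical value modulo $2\pi^2$.
\end{lem}

\begin{proof}
Put $b=\alpha(d\tau+\sigma\vartheta)$. On the tube in $Y$, the solution with the given boundary holonomy is $\qi b$. It contributes $-\frac12\alpha\psi'(\alpha)$ to $\CS$ and $\psi(\alpha)$ to the perturbation, and these cancel.

Near the boundary, $b$ is closed and has period zero on $\mu^l\lambda^{-k}$. It therefore extends to a closed form $b'$ on the new solid torus. The flat connection there with the given boundary holonomy is $\qi b'$, and it contributes zero to $\CS$.

Gauge transformations of a solid torus extend over the whole manifold. So we may put the given critical point in one of these two forms, and then replace it by the other.
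\end{proof}

\subsection{Filtered instanton homology}
Set $\F=\Z/2\Z$. After an arbitrarily small further holonomy perturbation, the critical points of a functional $\cL$ in $\widetilde\cB$ generate a Floer complex over $\F$, whose differential decreases $\cL$. A path of functionals gives a continuation chain map, and homotopic paths give homotopic maps. For the compactness, transversality and gluing theorems behind these statements we refer to \cite[Chapter 5]{Don}, \cite[Section 3]{KM-knot} and \cite[Section 3]{KM-unknot}. They require the critical points to be irreducible, but they do not require the cylinder functions to be small.

The regular values of $\cL$ are open, by compactness. They are dense, by Sard's theorem applied to finite dimensional local models. For regular values $r<s$, allowing $r=-\infty$, let $I^{(r,s)}(\cL)$ be the homology of the subquotient complex generated by the critical points with values in $(r,s)$. It vanishes if $(r,s)$ contains no critical value. For $r<s<s'$ there is a natural exact sequence
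\begin{equation}\label{eq:les}
\cdots\to I^{(r,s)}(\cL)\to I^{(r,s')}(\cL)\to I^{(s,s')}(\cL)\to I^{(r,s)}(\cL)\to\cdots .
\end{equation}

\begin{prop}\label{prop:floer}
Let $\cL$ and $\cL'$ be functionals on $Y$.
\begin{enumerate}
\item Suppose that $\cL'\le\cL+\delta$, $r+\delta\le r'$ and $s+\delta\le s'$. Then there is a continuation map $I^{(r,s)}(\cL)\to I^{(r',s')}(\cL')$. These maps are compatible with composition, and for $\cL'=\cL$ they are induced by inclusion.
\item Suppose that $|\cL-\cL'|\le\delta$ and that neither functional has a critical value within $3\delta$ of $r$ or $s$. Then $I^{(r,s)}(\cL)\to I^{(r+\delta,s+\delta)}(\cL')$ is an isomorphism.
\item Suppose that $\cL'\le\cL$ and that $r,s$ are regular values of every convex combination of $\cL$ and $\cL'$. Then $I^{(r,s)}(\cL)\to I^{(r,s)}(\cL')$ is an isomorphism.
\item Let $\cO\subset\widetilde\cB$ be an open set on which $\CS$ is bounded, with no critical point of $\cL$ on its boundary. Let $\chi(\cL,\cO)\in\Z/2\Z$ count the critical points in $\cO$ of a nearby nondegenerate perturbation. This count is constant along any path of functionals with no critical points on $\partial\cO$. If the critical points in $\cO$ are exactly those with values in $(r,s)$, then $\chi(\cL,\cO)\equiv\dim I^{(r,s)}(\cL)$.
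\end{enumerate}
\end{prop}

\begin{proof}
Along a downward gradient trajectory of a path $\cL_\xi$, the value increases by at most $\int\sup\partial_\xi\cL_\xi\,d\xi$. For the linear path from $\cL$ to $\cL'$ this is at most $\delta$. The bound is convex in the path, so the homotopies comparing a concatenation with a linear path respect the filtrations as well. This proves (1). It also shows that the groups do not depend on the small perturbations, whose effect is absorbed because the endpoints are regular values.

In (2), compose on either side with a continuation map in the opposite direction. The results are induced by inclusion, and are isomorphisms by \eqref{eq:les}. Part (3) follows by subdividing the segment and applying (2). In (4), the critical points in $\cO$ along a generic nearby path form a compact one-manifold, which gives the invariance. Finally, the dimensions of a finite complex and of its homology have the same parity.
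\end{proof}

For any $s\in\R$, let $I^s(\cL)$ be the direct limit of $I^{(-\infty,s')}(\cL)$ over regular values $s'<s$. The module in the introduction is $I(\cL)=\bigoplus_sI^s(\cL)$, where $h^\delta\colon I^s\to I^{s+\delta}$ is induced by inclusion. The Floer complex of $\CS$ on $T^3$ has zero differential for grading reasons, so $\wu(\CS)=0$.

\section{Lower bound for Gordian distance}\label{sec:lb}

We now prove Theorem~\ref{thm:lb}. The first lemma is \cite[Lemma 3.1]{Ali} with real exponents; compare \cite{Ush}. Write $\osc(f)=\sup f-\inf f$.

\begin{lem}\label{lem:alg}
For any functionals $\cL$ and $\cL'$ on $Y$, we have $\wu(\cL)\le\wu(\cL')+\osc(\cL-\cL')$.
\end{lem}

\begin{proof}
Put $\delta=\osc(\cL-\cL')$. Proposition~\ref{prop:floer}(1) gives module maps
\[f^+\colon I(\cL)\to I(\cL')\qquad\text{and}\qquad f^-\colon I(\cL')\to I(\cL),\]
which shift the level by $\sup(\cL'-\cL)$ and $\sup(\cL-\cL')$. Thus $f^-f^+=h^\delta$. If $z$ is torsion, then so is $f^+(z)$, and $h^{\delta'}f^+(z)=0$ implies $h^{\delta'+\delta}z=0$.
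\end{proof}

Fix a smooth, even, $2\pi$-periodic function $\psi_0$ with
\[|\psi_0'|\le1,\qquad \psi_0(\alpha)=\alpha-\pi/2\quad\text{for }\pi/4\le\alpha\le3\pi/4 .\]
Let $e\subset T^3$ be a circle parallel to $e_1$, with the product framing. Give a knot $J\subset S^3$ an orientation and its Seifert framing, and form the framed knot $e\#J\subset T^3\#S^3=T^3$. We define
\[\cL_{J,\theta}=\CS+\theta f_{e\#J,\psi_0}.\]
What follows holds for any choice of tube and metric. By Lemma~\ref{lem:floer}, the meridian of $e\#J$ has angle at most $\theta$ at every critical point. This remains true after adding cylinder functions with tubes disjoint from that of $e\#J$.

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
The flat connections on $T^3$ are nondegenerate. By compactness and the implicit function theorem, $\cL_{J',\theta}$ has exactly two critical points in $\cB$ when $\theta$ is small, one near each flat connection. Choose $\theta_0\le1$ so that, for $\theta\le\theta_0$, distinct critical values of $\cL_{J',\theta}$ differ by more than $8$.

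Let $d=d(J,J')$. Comparing with $\CS$ gives $\wu(\cL_{J,\theta})\le\pi\theta$, so we may assume that $2\theta^2d<\pi\theta$. The $d$ crossing changes can be performed simultaneously. That is, there are $d$ disjoint disks, each meeting $J$ twice with opposite signs, such that $\sigma_j$-filling on their boundaries $C_j$, with $\sigma_j=\pm1$, turns $J$ into $J'$. These fillings preserve the Seifert framing.

For small $\epsilon>0$, choose $\psi$ with $\psi(\alpha)=\alpha^2/2$ for $|\alpha|\le2\theta$ and $0\le\psi\le2\theta^2+\epsilon$. Set
\[\cL'=\cL_{J,\theta}+\sum_{j=1}^df_{C_j,\sigma_j\psi}.\]
The longitude of $C_j$ is a product of two conjugates of meridians of $J$ or their inverses. So its angle is at most $2\theta$ at any critical point of $\cL'$. By Lemmas~\ref{lem:floer} and \ref{lem:surgery}, every critical value of $\cL'$ is a critical value of $\cL_{J',\theta}$.

Suppose that $I(\cL')$ had a nonzero torsion class. Such a class comes from a level just above a critical value and survives until the next one, so $\wu(\cL')\ge8$. However, comparing with $\CS$ gives
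\[\wu(\cL')\le\pi\theta+d(2\theta^2+\epsilon)<8 .\]
Hence $\wu(\cL')=0$, and Lemma~\ref{lem:alg} gives $\wu(\cL_{J,\theta})\le d(2\theta^2+\epsilon)$. Now let $\epsilon\to0$.
\end{proof}

\section{A finite dimensional description of critical points}\label{sec:model}

In this section we construct the companions $K$. We then show that the critical points and values of $\cL_{P(K),\theta}$, and of certain perturbations of it, are approximated by those of functions on $\R^3$.

\subsection{The knots}\label{sec:knots}
The construction depends on integers $\sigma_1\ge0\ge\sigma_2$ and on positive integers $m,\nu,M,L$, where $L$ is a multiple of $M$. Put $N=\nu L^2/M^2$.

Let $U\subset S^3$ be the unknot, and let $V$ be a tubular neighborhood of $U$ with the Seifert framing. Let $c_+,c_-$ be two parallel meridians of $V$ lying outside $V$, and let $c_0$ be an unknot in a separate ball. Zero surgery on $c_0\cup c_+\cup c_-$ gives $S=\#^3(S^1\times S^2)$. Denote the cores of the surgery tori by $\gamma_0,\gamma_\pm$, and frame them by the meridians of $c_0,c_\pm$.

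The spanning disks of $c_0,c_\pm$ cap off to disjoint spheres $\Sigma_0,\Sigma_\pm\subset S$. Each meets the corresponding core once. The sphere $\Sigma_0$ misses $V$, while each $\Sigma_\pm$ meets $V$ in a meridian disk. Take a base point in $V$, and let $x,y_\pm$ be the free generators of $\pi_1(S)$ dual to these spheres, oriented so that $U$ represents $y_+y_-$. Consider the words
\[v_1=[x,y_+]^{mM}\qquad\text{and}\qquad v_2=[x,y_+]^M .\]

For $j=1,2$, take two slightly enlarged meridian disks of $V$ near the base point. Join them by a thin band outside $V$ whose core crosses the spheres as the word $v_j$ prescribes. Twist the band so that the resulting disk $D_j$ meets $U$ twice with opposite signs. We take $D_1$ and $D_2$ disjoint from each other and from $\gamma_0,\gamma_\pm$. Their union meets $\Sigma_0$ in $2(m+1)M$ arcs. Let $C_j=\partial D_j$, framed by $D_j$. Now perform the following fillings:
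\begin{equation}\label{eq:fill}
\tfrac1N\text{ on }\gamma_0,\qquad\pm\tfrac1L\text{ on }\gamma_\pm,\qquad\sigma_1\text{ on }C_1,\qquad\sigma_2\text{ on }C_2 .
\end{equation}

The first three amount to twisting along the unlink $c_0\cup c_+\cup c_-$, so they return $S^3$. The twists along $c_+$ and $c_-$ are opposite, so $V$ is still unknotted and still has the Seifert framing. The disks $D_j$ survive these fillings. The last two fillings insert $|\sigma_j|$ full twists in the two strands of $U$ through $D_j$, and again preserve the Seifert framing.

Let $K\subset S^3$ be the image of $U$. It is unknotted by changing $|\sigma_1|$ crossings of one sign and $|\sigma_2|$ crossings of the other. A pattern $P\subset V$ becomes the satellite $P(K)$.

\subsection{The functionals}
Fix a pattern $P\subset V$ with winding number $w>0$. Arrange that it meets each of the meridian disks above in $n$ points. Form the connected sum of pairs
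\[(Y_0,J_0)=(T^3,e)\#(S,P)\]
near the base point. The framed knot $J_0$ represents $(y_+y_-)^we_1$. The fillings \eqref{eq:fill} turn $(Y_0,J_0)$ into $(T^3,e\#P(K))$.

We use $x,y_\pm$ also for the holonomies along these loops. For $\varphi>0$, consider the function
\begin{equation}\label{eq:first}
(y_+,y_-)\longmapsto\frac1w\,\psi_0\big(|(y_+y_-)^w\qi|\big)+\frac{|y_+|^2-|y_-|^2}{2\varphi},\qquad|y_\pm|\le1 .
\end{equation}
After multiplication by $\varphi$, it is a perturbation of size $O(\varphi)$ of a nondegenerate quadratic form in exponential coordinates. So for all small $\varphi$ it has exactly one critical point, which is nondegenerate. Fix such a $\varphi$, with $\varphi\le w/(2n)$. By uniqueness, the critical point is fixed under conjugation by $e^{\qi\R}$. Restricting \eqref{eq:first} to $y_\pm\in e^{\qi\R}$ shows that the critical point is
\[y_*=(e^{-\qi\varphi},e^{\qi\varphi}),\]
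and that the critical value is zero. Set
\[t=\varphi/L\qquad\text{and}\qquad\theta=t/w .\]

Next we add some auxiliary perturbations. Choose three tubes with a common base disk, representing $x$, $e_1$ and $e_2$. Take them disjoint from $J_0$, $\gamma_0$, $\gamma_\pm$, $D_j$ and $\Sigma_\pm$. The first meets $\Sigma_0$ in one disk, and the other two miss it. Define a conjugation invariant map
\[\eta\colon\SU^3\to\R^3,\qquad\eta(x,a_1,a_2)=-M\big(\mathrm{Re}(xa_1),\mathrm{Re}(xa_2),\mathrm{Re}(xa_1a_2)\big),\]
so that $\eta(x,\qi,\qj)=M\,\mathrm{Im}(x)$. For a connection $A$, write $\eta(A)$ for its value on the holonomies along the cores of the three tubes.

For a compactly supported smooth function $g$ on $\R^3$, let $f_g$ be the cylinder function of $g\circ\eta$. On the filled manifold $T^3$, put
\[\cL_g=\cL_{P(K),\theta}+t^2f_g .\]
This depends affinely on $g$, and $g\le g'$ implies $\cL_g\le\cL_{g'}$. Finally, for $\eta\in\R^3$ let
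\[r(\eta)=|\eta-e^{-\qi\varphi}\eta e^{\qi\varphi}|=2\sin\varphi\cdot\mathrm{dist}(\eta,\R\qi),\]
and define the smooth proper function
\begin{equation}\label{eq:Phi}
\Phi(\eta)=2\sigma_1\sin^2\big(m\,r(\eta)\big)+2\sigma_2\sin^2r(\eta)+\frac{|\eta|^2}{2\nu\varphi^2}.
\end{equation}

\begin{prop}\label{prop:model}
Fix $P,\varphi,\sigma_1,\sigma_2,m,\nu$. Let $\cG$ be the convex hull of finitely many compactly supported smooth functions on $\R^3$, and let $0<\epsilon<1$. For every sufficiently large $M$ there is a constant $c$ with the following property. If $L$ is sufficiently large, $g\in\cG$, and $A\in\widetilde\cB$ is a critical point of $\cL_g$ with $|\cL_g(A)|\le2$, then
\[\big|\nabla(\Phi+g)(\eta(A))\big|<\epsilon\qquad\text{and}\qquad\big|t^{-2}\cL_g(A)-c-(\Phi+g)(\eta(A))\big|<\epsilon .\]
\end{prop}

\subsection{Locating the critical points}
We first prove two lemmas. The notation $O(\cdot)$ refers to $t\to0$ with $M$ fixed, uniformly in $g\in\cG$.

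\begin{lem}\label{lem:apriori}
There is a constant $C$, independent of $M$, $L$ and $g\in\cG$, such that the holonomies of every critical point of $\cL_g$ satisfy
\[|\lambda_{C_j}|\le2n\theta,\qquad N|\mu_{\gamma_0}|\le C/M,\qquad L|\mu_{\gamma_\pm}|\le\tfrac12+O(t).\]
\end{lem}

\begin{proof}
Let $\mu_V$ be the boundary of any one of the chosen meridian disks of $V$. By \eqref{eq:angle}, $|\mu_V|\le n\theta$. Thus $|\lambda_{C_j}|\le2n\theta$, and the filling gives $|\mu_{C_j}|\le2n|\sigma_j|\theta$.

Consider an arc in which $D_j$ meets one of the spheres, and a loop in that sphere encircling the arc. The arc cuts $D_j$ into two halves. The loop bounds a disk which encloses one half, misses $C_j$, and meets $V$ in two meridian disks. Replace these two disks by the short annulus in $\partial V$ between them. The result is a punctured torus on which the connection is flat, with generating curves $\mu_V$ and $\mu_{C_j}$. The loop is their commutator, so by \eqref{eq:angle} its angle is at most $2\pi n^2|\sigma_j|\theta^2$.

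The meridian $\mu_{\gamma_0}$ bounds the part of $\Sigma_0$ outside the tube about $\gamma_0$. This part contains $2(m+1)M$ such arcs and one meridian disk of a tube of $t^2f_g$, and the connection is flat on the rest of it. Since $\|d(g\circ\eta)\|_\infty$ is at most a constant times $M$, we get $|\mu_{\gamma_0}|\le C'Mt^2$ with $C'$ independent of $M$. The second inequality follows, because $Nt^2=\nu\varphi^2/M^2$.

In the same way, the spheres $\Sigma_\pm$ give $|\mu_{\gamma_\pm}|\le n\theta+O(t^2)$. Finally, $Ln\theta=n\varphi/w\le\frac12$.
\end{proof}

Fix $\psi_1$ with $\psi_1(\alpha)=\alpha^2/2$ for $|\alpha|\le\pi/2$. On $Y_0$, for $0\le\kappa\le1$, define
\begin{align*}
H_\kappa&=\CS+\kappa\,(\sigma_1f_{C_1,\psi_1}+\sigma_2f_{C_2,\psi_1}),\\
W_1&=\tfrac1wf_{J_0,\psi_0}+\tfrac1\varphi\,(f_{\gamma_+,\psi_1}-f_{\gamma_-,\psi_1}),\\
W_2&=\tfrac{M^2}{\nu\varphi^2}f_{\gamma_0,\psi_1}+f_g .
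\end{align*}
None of these depends on $L$. Since $1/L=t/\varphi$ and $1/N=t^2M^2/(\nu\varphi^2)$, the functional
\begin{equation}\label{eq:family}
H_1+tW_1+t^2W_2
\end{equation}
is obtained from $\cL_g$ by trading the five fillings \eqref{eq:fill} for perturbations, as in Lemma~\ref{lem:surgery}.

The flat connections on $Y_0$ form two components, one for each flat connection on $T^3$. Let $R$ be the component on which $\CS=0$. In the gauge where $e_1,e_2$ have holonomies $\qi,\qj$, the coordinates $(x,y_+,y_-)$ identify $R$ with $\SU^3$. For $\rho\in R$, the Mayer--Vietoris sequence gives $\dim H^1(Y_0;\mathrm{ad}\rho)=9$, so this group is the tangent space of $R$. Where $|y_\pm|\le1$, the restriction $W_1|_R$ is the function \eqref{eq:first}.

\begin{lem}\label{lem:reduce}
For small $t$, the critical points of \eqref{eq:family} near $R$ have the form $\rho+O(t)$, where $\rho$ is a critical point of a function
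\[S_t=tW_1+t^2(W_2+Q)+O(t^3)\]
on $R$, and the critical value is $S_t(\rho)$. The error estimate holds in $C^1$. The function $Q$ is smooth and independent of $g$, and for some constant $c$ it satisfies
\[Q(x,y_*)=c+\frac12\sum_{j=1}^2\sigma_j\,\big|\qi-v_j\qi v_j^{-1}\big|^2,\]
where the words $v_j$ are evaluated at $(x,y_*)$.
\end{lem}

\begin{proof}
The curves $C_j$ are null-homotopic. So $f_{C_j,\psi_1}$ and its derivative vanish on $R$, and $R$ is critical for each $H_\kappa$.

Fix $\rho\in R$ and trivialize it near $D_j$. For an $\mathrm{ad}\rho$-valued one-form $b$, let $\ell_{j,\zeta}(b)\in\R^3$ be the integral of $b$ along the parallel of $C_j$ through $\zeta\in D^2$. Then
\begin{equation}\label{eq:hess}
\Hess H_\kappa(b,b)=\Hess\CS(b,b)+\kappa\sum_j\sigma_j\int_{D^2}|\ell_{j,\zeta}(b)|^2\varpi .
\end{equation}
Write $\varpi_j$ for the pullback of $\varpi$ to the tube about $C_j$. The linearized critical point equation, with an inhomogeneous term $\Omega$, is
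\begin{equation}\label{eq:lin}
d_\rho b=\kappa\sum_j\sigma_j\,\ell_{j,\zeta}(b)\,\varpi_j+\Omega .
\end{equation}

Suppose that the two-form $\Omega$ vanishes on the tubes about $C_1$ and $C_2$. Then $d_\rho b$ vanishes on the annuli swept out by parallels of $C_j$, so $\ell_{j,\zeta}(b)$ does not depend on $\zeta$. Stokes' theorem on the part of $D_j$ outside the tube gives
\begin{equation}\label{eq:flux}
\ell_{j,\zeta}(b)=\int_{D_j}\Omega .
\end{equation}
Taking $\Omega=0$, we see that the kernel of the Hessian modulo gauge is $H^1(Y_0;\mathrm{ad}\rho)$. Thus $R$ is a nondegenerate critical manifold of every $H_\kappa$.

We can therefore solve the equations normal to $R$ by the implicit function theorem. This Lyapunov--Schmidt reduction gives a function $S_t(\rho)$, smooth in $(t,\rho,g)$, with the stated expansion. To identify $Q$, let $\rho=(x,y_*)$. This is a critical point of $W_1|_R$, so $dW_1$ annihilates the kernel of the Hessian. Hence the quadratic function
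\[b\longmapsto\tfrac12\Hess H_\kappa(b,b)+dW_1(b)\]
has a unique critical value $Q_\kappa$, and Taylor expansion gives $Q(\rho)=Q_1$.

The critical points of this quadratic function solve \eqref{eq:lin}, where $\Omega$ represents $dW_1$. This form is supported in the tubes about $J_0$ and $\gamma_\pm$. On the tube about $J_0$, it is $\varpi/w$ times the parallel section which equals $\qi$ at the base point. The holonomy $y_+y_-$ of $V$ is trivial, so this section extends to a parallel section over $V$. Consequently, the flux of $\Omega$ through a meridian disk of $V$ is $\pm\qi$. The disk $D_j$ misses $\gamma_\pm$, and it contains two oppositely oriented meridian disks joined along $v_j$. So
\[\Big|\int_{D_j}\Omega\Big|=\big|\qi-v_j\qi v_j^{-1}\big| .\]
The derivative of a critical value with respect to a parameter is the partial derivative of the function at the critical point. By \eqref{eq:hess} and \eqref{eq:flux},
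\[\frac{dQ_\kappa}{d\kappa}=\frac12\sum_j\sigma_j\,\big|\qi-v_j\qi v_j^{-1}\big|^2 .\]

It remains to see that $Q_0$ does not depend on $x$. We have $Q_0=\frac12dW_1(b)$ for any $b$ with $d_\rho b=\Omega$. Write $Y_0=Y_0'\#(S^1\times S^2)$, where the last summand comes from $c_0$. The tubes of $W_1$ lie in $Y_0'$, and the restriction of $\rho$ to $Y_0'$ does not depend on $x$. Since $y_*$ is critical for \eqref{eq:first}, the equation $d_\rho b=\Omega$ can be solved on $Y_0'$. After subtracting an exact form, the solution vanishes on the connected sum ball. Its extension by zero then computes $Q_0$ for every $x$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
Take $M>C$ and then $L$ large. By Lemma~\ref{lem:apriori}, Lemma~\ref{lem:surgery} applies to all five fillings with $\alpha_0=\pi/2$. So $A$ gives a critical point $A'$ of \eqref{eq:family}, with the same value modulo $2\pi^2$ and with $\eta(A')=\eta(A)$.

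The curvature of $A'$ is $O(t)$ in every tube and zero elsewhere. By Uhlenbeck compactness and elliptic regularity, $A'$ approaches the space of flat connections as $t\to0$, uniformly in $A$ and $g$. Since $|\cL_g(A)|\le2$, it approaches $R$. By Lemma~\ref{lem:reduce}, $A'=\rho+O(t)$ and $\cL_g(A)=S_t(\rho)$ for a critical point $\rho=(x,y)$ of $S_t$. Moreover, Lemma~\ref{lem:apriori} gives
\[|x|\le C/M+O(t)\qquad\text{and}\qquad|y_\pm|\le\tfrac12+O(t).\]

The equation $\partial_yS_t=0$ shows that the gradient of \eqref{eq:first} at $y$ is $O(t)$, so $y=y_*+O(t)$. Put $F_M(x)=(W_2+Q)(x,y_*)-c$. The restriction $W_1|_R$ does not depend on $x$, and it vanishes together with its derivative at $y_*$. Therefore
\begin{equation}\label{eq:approx}
\nabla F_M(x)=O(t),\qquad t^{-2}\cL_g(A)=c+F_M(x)+O(t).
\end{equation}
Also $\eta(A)=M\,\mathrm{Im}(x)+O(t)$.

Now use $\eta=M\,\mathrm{Im}(x)$ as a coordinate near $x=1$, on the ball $|\eta|\le C+1$. As $M\to\infty$,
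\[M^2|x|^2\to|\eta|^2\qquad\text{and}\qquad M\log[x,e^{-\qi\varphi}]\to\eta-e^{-\qi\varphi}\eta e^{\qi\varphi}\]
in $C^1$ on this ball. The last vector is perpendicular to $\qi$ and has length $r(\eta)$. For any $\xi\perp\qi$ we have $|\qi-e^\xi\qi e^{-\xi}|^2=4\sin^2|\xi|$. Hence $F_M\to\Phi+g$ in $C^1$, uniformly in $g$. Choose $M$ so large that the $C^1$ distance is less than $\epsilon/2$. Then \eqref{eq:approx} gives the proposition for all large $L$.
\end{proof}

\section{Lower bound for satellites}\label{sec:sat}

The function $\Phi$ has two deep wells separated by a high barrier. We show that they give a torsion class of large order.

\begin{proof}[Proof of Theorem~\ref{thm:sat}]
Discard the patterns of winding number zero, and orient the others so that $w>0$. Add the core of the solid torus to $\mathcal P$, and the unknot to $\mathcal J$. Choose $(\sigma_1,\sigma_2)$ to be $(n_+,-n_-)$ or $(n_-,-n_+)$, so that the knots of Section~\ref{sec:knots} are unknotted by changing $n_+$ positive and $n_-$ negative crossings. It suffices to choose the other parameters so that
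\begin{equation}\label{eq:goal}
d(P(K),J')\ge w(P)^2(n_++n_-)\qquad\text{for all }P\in\mathcal P,\ J'\in\mathcal J .
\end{equation}
Fix one $\varphi$ which is small enough for all the patterns.

\medskip
\emph{Step 1. The wells.} Let $m$ be even. Choose $\eta_1,\eta_2\perp\qi$ with $r(\eta_1)=\pi/2$ and $r(\eta_2)=3\pi/2$. These points are separated by the cylinder $r=\pi+\pi/(2m)$. By \eqref{eq:Phi},
\[\Phi(\eta_j)=2\sigma_2+\frac{|\eta_j|^2}{2\nu\varphi^2},\qquad\Phi\ge2\sigma_1+2\sigma_2\sin^2\frac{\pi}{2m}\ \text{ on the cylinder.}\]
For large $m$ and $\nu$, we can therefore choose $s_1<s_2$ such that $\Phi(\eta_j)<s_1$, $\Phi>s_2$ on the cylinder, and
\begin{equation}\label{eq:gap}
s_2-s_1>2(n_++n_-)-2/w(P)^2\qquad\text{for all }P\in\mathcal P .
\end{equation}
We take $s_1$ and $s_2$ to be regular values of $\Phi$.

The compact set $\{\Phi\le s_2\}$ lies in the interiors of two disjoint smooth balls $B_1\ni\eta_1$ and $B_2\ni\eta_2$. Indeed, for $B_1$ take a long finite piece of the solid cylinder. For $B_2$ take a thick cup surrounding the side and the bottom of $B_1$. Round the corners of both.

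\medskip
\emph{Step 2. Comparison functions.} We construct four smooth functions on $\R^3$, each equal to $\Phi$ outside a compact set.

Identify $B_j$ with the unit ball so that $\eta_j$ is its center, and let $\varrho$ be the squared radius. Choose $\Psi_-\le\Phi\le\Psi_+$ so that both $\Psi_\pm$ are functions of $\varrho$ with positive derivative on each $B_j$, and so that
\[\Psi_+(\eta_j)<s_1,\qquad\Psi_->s_2\ \text{ outside the interiors of }B_1\text{ and }B_2 .\]
For $\Psi_+$, use a number between $\Phi(\eta_j)$ and $s_1$ plus a large multiple of $\varrho$. For $\Psi_-$, stay below $\min\Phi$ until $\varrho$ is close to $1$, and then rise just above $s_2$. Extend both by a partition of unity. No convex combination of $\Psi_-$ and $\Psi_+$ has a critical value in $[s_1,s_2]$. The only critical points of $\Psi_+$ with values below $s_1$ are the nondegenerate minima $\eta_1$ and $\eta_2$.

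For $j=1,2$, choose $\Psi_j\ge\Psi_+$ whose only critical point is a nondegenerate minimum at $\eta_j$, with $\Psi_j(\eta_j)<s_1$. To construct it, note that outside a large ball $\Phi$ has positive derivative along the rays from $\eta_j$. In that region, interpolate radially from $|\eta-\eta_j|^2-\Lambda$ to $\Phi$, where $\Lambda$ is large. The result has only one critical point. Compose it with an increasing diffeomorphism of $\R$ which is at least the identity and equals it for large arguments. Choose this diffeomorphism to send the minimum value into $(\Psi_+(\eta_j),s_1)$ and then to rise steeply.

Finally, let $O_j$ be a small open round ball about $\eta_j$. We require that on its closure $\Psi_+<s_1$, and that $\Psi_+$ and $\Psi_j$ have positive definite Hessians there. Then no convex combination of $\Psi_+$ and $\Psi_j$ has a critical point on $\partial O_j$.

\medskip
\emph{Step 3. Choice of the knot.} Let $\cG$ be the convex hull of the functions $\Psi-\Phi$, for $\Psi=\Phi,\Psi_\pm,\Psi_1,\Psi_2$. By compactness, the assertions above about the positions and values of critical points persist for points where $|\nabla\Psi|<\epsilon$, with an error $\epsilon$ allowed in the values, once $\epsilon$ is small. Here ``equal to $\eta_j$'' is replaced by ``in $O_j$''. Fix such an $\epsilon$. Choose $M$, and then $L$, so large that Proposition~\ref{prop:model} holds for every $P\in\mathcal P$. We also require that $\theta\le\theta_0$ for every $J'\in\mathcal J$.

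Fix $P$, and abbreviate
\[\cL[\Psi]=\cL_{\Psi-\Phi},\qquad I(\Psi,s)=I^{(-1,\,t^2(c+s))}(\cL[\Psi]),\qquad I(\Psi,\infty)=I^{(-1,1)}(\cL[\Psi]).\]
The set where $|\nabla\Psi|<1$ is bounded, so the critical values of $\cL[\Psi]$ in $[-2,2]$ are $O(t^2)$. Also $|\cL[\Psi]-\CS|=O(t)$. For large $L$, Proposition~\ref{prop:floer}(2) and (3) give
\begin{equation}\label{eq:total}
I(\Psi,\infty)\cong I^{(-1,1)}(\CS)=\F,
\end{equation}
and show that the continuation maps between the groups $I(\Psi,\infty)$ are isomorphisms.

\medskip
\emph{Step 4. The group $I(\Psi_+,s_1)$ has dimension at least two.} Put
\[\cO_j=\{A\in\widetilde\cB:\ |\CS(A)|<1,\ \eta(A)\in O_j\}.\]
The critical points of $\cL[\Psi_j]$ in $\cO_j$ are exactly those with values in $(-1,1)$. So $\chi(\cL[\Psi_j],\cO_j)=1$, by \eqref{eq:total}. No functional on the segment from $\cL[\Psi_j]$ to $\cL[\Psi_+]$ has a critical point on $\partial\cO_j$. Hence $\chi(\cL[\Psi_+],\cO_j)=1$ for $j=1,2$.

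The critical points of $\cL[\Psi_+]$ which contribute to $I(\Psi_+,s_1)$ are exactly those in the disjoint union $\cO_1\cup\cO_2$. By Proposition~\ref{prop:floer}(4), this group has even dimension.

The group is also nonzero. Indeed, the composition
\[I(\Psi_1,s_1)\to I(\Psi_+,s_1)\to I(\Psi_+,\infty)\]
equals the composition of the two isomorphisms $I(\Psi_1,s_1)\to I(\Psi_1,\infty)\to I(\Psi_+,\infty)$. So the dimension is at least two.

\medskip
\emph{Step 5. The torsion class.} The composition
\[I(\Psi_+,s_1)\to I(\Phi,s_1)\to I(\Phi,s_2)\to I(\Psi_-,s_2)\]
equals the composition $I(\Psi_+,s_1)\to I(\Psi_-,s_1)\to I(\Psi_-,s_2)$. By Step 2, Proposition~\ref{prop:floer}(3) and \eqref{eq:les}, both of the latter maps are isomorphisms. Thus $I(\Phi,s_1)\to I(\Phi,s_2)$ has rank at least two. By \eqref{eq:total}, some class $\bar z\in I(\Phi,s_1)$ is nonzero in $I(\Phi,s_2)$ but zero in $I(\Phi,\infty)$.

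Write $\cL=\cL[\Phi]=\cL_{P(K),\theta}$. The connecting map $I(\Phi,s_1)\to I^{-1}(\cL)$ factors through $I(\Phi,\infty)$. So $\bar z$ lifts to a class $z\in I^{t^2(c+s_1)}(\cL)$. The image of $z$ in $I^1(\cL)$ comes from $I^{-1}(\cL)$, and after changing the lift we may assume that this image is zero. Then $z$ is torsion, and it is still nonzero at the level $t^2(c+s_2)$. Hence
\[\wu(\cL_{P(K),\theta})\ge t^2(s_2-s_1)=w^2\theta^2(s_2-s_1).\]
Theorem~\ref{thm:lb} and \eqref{eq:gap} now give
\[d(P(K),J')\ge\tfrac12w^2(s_2-s_1)>w^2(n_++n_-)-1 .\]
Since the Gordian distance is an integer, this proves \eqref{eq:goal}.
\end{proof}

\section{Examples}\label{sec:ex}

We first recall the upper bound from \cite[Section 1.2]{HLP}. Suppose that a diagram of $K$ is unknotted by changing $n_+$ positive and $n_-$ negative crossings. Draw $K_{p,q}$ using $p$ parallel copies of this diagram, and change the $p^2$ crossings over each of the chosen ones. The writhe of the companion drops by $2(n_+-n_-)$, so
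\begin{equation}\label{eq:upper}
d\big(K_{p,q},\,T_{p,\,q-2p(n_+-n_-)}\big)\le p^2(n_++n_-).
\end{equation}

\begin{cor}\label{cor:cables}
Fix $n_+,n_-\ge0$, not both zero, and finitely many coprime pairs $(p,q)$ with $p\ge2$. There are infinitely many knots $K$ with $u(K)=n_++n_-$ such that, for each of these pairs, equality holds in \eqref{eq:upper} and
\[u(K_{p,q})\ge p^2\,u(K).\]
If $q=2p(n_+-n_-)\pm1$, then $u(K_{p,q})=p^2\,u(K)$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:sat} to the given cabling patterns, with $\mathcal J$ consisting of the unknot and the torus knots in \eqref{eq:upper}. The last assertion holds because $T_{p,\pm1}$ is the unknot. To get infinitely many knots, add the core pattern to $\mathcal P$ and the knots already found to $\mathcal J$. The new knot is at positive distance from each of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cable}]
Take $n_+=n_-=n/2$ and $q=1$ in Corollary~\ref{cor:cables}.
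\end{proof}

For instance, there are infinitely many knots with $u(K)=2$ and $u(K_{2,1})=8$. For these knots, the bound of \cite{HLP} quoted in the introduction is at most $3$. Every odd integer has the form $4k\pm1$, so for every odd $q$ there are nontrivial knots with $u(K_{2,q})=4\,u(K)$.

When $n_+=n_-$, the argument for \eqref{eq:upper} applies to any pattern $P$ whose wrapping and winding numbers agree. With Theorem~\ref{thm:sat}, it gives knots $K$ for which $d(P(K),P(U))=w(P)^2u(K)$. In particular, for any $p_1,\dots,p_k$ there are nontrivial knots whose iterated cables satisfy
\[u(K_{p_1,1;\dots;p_k,1})=(p_1\cdots p_k)^2\,u(K).\]

Finally, taking $(n_+,n_-)=(1,0)$ gives knots with $u(K)=1$ and $u(K_{2,1})\ge4$. The trefoil $T_{2,3}$ is also unknotted by changing one positive crossing, but its $(2,1)$-cable has unknotting number at most $3$ \cite[Section 1.2]{HLP}. So no formula expresses $u(K_{p,q})$ in terms of $p$, $q$ and $u(K)$.

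\begin{thebibliography}{DISST}

\bibitem[AE]{AE}
Akram Alishahi and Eaman Eftekhary.
\newblock Knot Floer homology and the unknotting number.
\newblock arXiv:1810.05125.

\bibitem[Ali]{Ali}
Akram Alishahi.
\newblock The Bar-Natan homology and unknotting number.
\newblock arXiv:1710.07874.

\bibitem[BD]{BD}
Peter Braam and Simon Donaldson.
\newblock Floer's work on instanton homology, knots and surgery.
\newblock In {\em The Floer memorial volume}, Progr. Math. 133, pages 195--256. Birkh\"auser, 1995.

\bibitem[BPS]{BPS}
Paul Biran, Leonid Polterovich and Dietmar Salamon.
\newblock Propagation in Hamiltonian dynamics and relative symplectic homology.
\newblock {\em Duke Math. J.}, 119:65--118, 2003.

\bibitem[CZZ]{CZZ}
Daren Chen, Ian Zemke and Hugo Zhou.
\newblock Unknotting number and L-space satellite operations.
\newblock arXiv:2609.14520.

\bibitem[DISST]{DISST}
Aliakbar Daemi, Hayato Imori, Kouki Sato, Christopher Scaduto and Masaki Taniguchi.
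\newblock Instantons, special cycles, and knot concordance.
\newblock arXiv:2209.05400.

\bibitem[DML]{DML}
Aliakbar Daemi, Mike Miller Eismeier and Tye Lidman.
\newblock Filtered instanton homology and cosmetic surgery.
\newblock arXiv:2410.21248.

\bibitem[Don]{Don}
Simon Donaldson.
\newblock {\em Floer homology groups in Yang--Mills theory}.
\newblock Cambridge Tracts in Math. 147. Cambridge University Press, 2002.

\bibitem[DS]{DS}
Aliakbar Daemi and Christopher Scaduto.
\newblock Chern--Simons functional, singular instantons, and the four-dimensional clasp number.
\newblock arXiv:2007.13160.

\bibitem[HLP]{HLP}
Jennifer Hom, Tye Lidman and JungHwan Park.
\newblock Unknotting number and cabling.
\newblock arXiv:2206.04196.

\bibitem[KM04]{KM-Dehn}
Peter Kronheimer and Tomasz Mrowka.
\newblock Dehn surgery, the fundamental group and $SU(2)$.
\newblock {\em Math. Res. Lett.}, 11:741--754, 2004.

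\bibitem[KM11a]{KM-knot}
Peter Kronheimer and Tomasz Mrowka.
\newblock Knot homology groups from instantons.
\newblock {\em J. Topol.}, 4:835--918, 2011.

\bibitem[KM11b]{KM-unknot}
Peter Kronheimer and Tomasz Mrowka.
\newblock Khovanov homology is an unknot-detector.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 113:97--208, 2011.

\bibitem[KM19]{KM-conc}
Peter Kronheimer and Tomasz Mrowka.
\newblock Instantons and some concordance invariants of knots.
\newblock arXiv:1910.11129.

\bibitem[Ush]{Ush}
Michael Usher.
\newblock Boundary depth in Floer theory and its applications to Hamiltonian dynamics and coisotropic submanifolds.
\newblock {\em Israel J. Math.}, 184:1--57, 2011.

\end{thebibliography}

\end{document}
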